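\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\can}{\mathsf{can}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dTV}{d_{\mathrm{TV}}}

\begin{document}
\title{Turnstile Streaming Algorithms Are Linear Sketches,\\ for Stream Lengths Independent of the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Known reductions from turnstile streaming to linear sketching run the algorithm on streams that are longer than the dimension $n$ of the frequency vector. The recent reduction of Jiang, Liu, and Yu uses $\poly(D,n)$ updates for vectors of norm at most $D$, and turns $S$ bits of space into a sketch of $O(S)$ bits.

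We remove the dependence on $n$. Suppose that an $S$-bit algorithm solves a problem on streams of length $\poly(k,S,1/\epsilon)$ whose final vector has $\ell_1$ norm at most $k$. Then a linear sketch with $S+1$ bits solves the same problem, and its error probability is larger by at most $\epsilon$. More generally, for every $2\le P\le k$, streams of length $k\cdot\poly(P,S,\log k,1/\epsilon)$ give a sketch with $(S+1)\log k/\log P$ bits. Thus a length that is nearly linear in the size of the input already suffices. The trade-off is optimal up to a constant factor for $P\ge\log k$, and neither the extra bit nor the polynomial dependence of the length on $S$ can be avoided. The results also hold for strict turnstile streams.

The proof hides each piece of the input among random decoys. This gives an additive, but nonlinear, encoding into a small group. A new linearity test, whose queries are nearly as sparse as the input, then makes the encoding linear.
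\end{abstract}

\section{Introduction}

A turnstile stream presents a vector $x\in\Z^n$ as a sequence of updates $\pm e_i$, and an algorithm must answer a question about $x$ while using little memory. The standard method is a linear sketch. The algorithm stores the image $\cA x$ of $x$ under a random homomorphism into a small Abelian group, and decodes the answer from it.

Li, Nguyen, and Woodruff~\cite{LNW} proved that this method is universal for algorithms that are correct on extremely long streams. Kallaugher and Price~\cite{KP} proved that it is not universal when the stream is longer than $\|x\|_1$ by only a constant factor. Jiang, Liu, and Yu~\cite{JLY} recently established universality at polynomial length. For inputs with $\|x\|_2\le D$, they convert an $S$-bit algorithm with error $\delta$ into an $O(S)$-bit sketch with error $3\delta$. The algorithm must be correct on streams of length $R^4$, where $R\ge\max\{n^8,D^3,\delta^{-3}\}$.

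All of these reductions add noise to every coordinate, so their streams have at least $n$ updates. The dimension, however, is the size of the universe, and it is often far larger than the data. A stream of points from $[\Delta]^d$ has dimension $\Delta^d$, and a stream of $d$-bit keys has dimension $2^d$. For such problems a stream of length $\poly(n)$ can be exponentially longer than the input. We ask whether algorithms are still linear sketches when the stream length is bounded in terms of the input and the memory alone.

\subsection{Our results}

We show that they are. A problem may be any relation between final vectors and outputs, so approximation, search, and promise problems are included.

\begin{theorem}[Dimension-free reduction]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $S\ge1$ and $k\ge2$ be integers, let $2\le P\le k$ and $0<\epsilon\le1/2$, and let $\cX\subseteq\{x\in\Z^n:\|x\|_1\le k\}$. Suppose that a randomized $S$-bit algorithm solves a problem with error probability at most $\delta$ on every stream of length at most
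\[
k\cdot(PS\log k/\epsilon)^C
\]
whose final vector lies in $\cX$. Then a randomized linear sketch of dimension at most $S$ and size at most
\[
(S+\epsilon)\,\frac{\log k}{\log P}\quad\text{bits}
\]
solves the problem with error probability at most $\delta+\epsilon$ on every $x\in\cX$. If $\cX\subseteq\Z_{\ge0}^n$, the algorithm only needs to be correct on strict streams.
\end{theorem}

Neither the length nor the size depends on $n$, even logarithmically. Three choices of $P$ are of particular interest.
\begin{center}
\begin{tabular}{lll}
\hline
 & Stream length & Sketch size in bits\\
\hline
$P=k$ & $\poly(k,S,1/\epsilon)$ & $S+1$\\
$P=k^\alpha$ & $k^{1+O(\alpha)}\,\poly(S,\log k,1/\epsilon)$ & $(S+1)/\alpha$\\
$P=2$ & $k\cdot\poly(S,\log k,1/\epsilon)$ & $(S+1)\log k$\\
\hline
\end{tabular}
\end{center}
Integer vectors satisfy $\|x\|_1\le\|x\|_2^2$. The first line therefore replaces the length $\poly(D,n)$ of~\cite{JLY} by $\poly(D,S)$, and the size $O(S)$ by $S+1$. Since one may assume $S\le n\log(2D+1)$, it contains their exact reduction for relations, apart from the degree of the polynomial. In the other direction, a lower bound of $s$ bits for sketches gives a lower bound of $s-1$ bits on streams of length $\poly(k,s)$, and of $s/\log k-1$ bits on streams of length $k\cdot\poly(s,\log k)$, for slightly smaller constant error and any universe.

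The losses in Theorem~\ref{thm:main} are necessary.

\begin{theorem}[Optimality]\label{thm:lower}
In each case below there is a problem on vectors of $\ell_1$ norm at most $k$, and an algorithm that solves it with error at most $0.01$ on streams of length at most $L$. The lower bounds hold for all linear sketches with error at most $0.4$.
\begin{enumerate}
\item Let $k=200r^2\ell$ with integers $r,\ell\ge1$, and let $L\ge k$. The algorithm uses $O(r\log(2rL/k))$ bits, and sketches need more than $r\log\ell$ bits.
\item Let $k=2$ and $L\ge2$. The algorithm uses $O(L^2)$ bits, and sketches need $\Omega(2^L)$ bits.
\item Let $k=200S^2$ and $L=2^S/100-1$. The algorithm uses $S$ bits, and sketches need more than $S$ bits.
\end{enumerate}
\end{theorem}

Take $L=kP^{O(1)}$ and $r\le\min\{P,k^{1/3}\}$ in item~1. It then shows that the factor $\log k/\log P$ is optimal up to a constant whenever $P\ge\log k$. By item~2, the stream length must grow polynomially with $S$. By item~3, $S+1$ cannot be replaced by $S$.

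We do not determine the best exponent $C$, and ours is large. As in~\cite{LNW,JLY}, the sketch is not efficiently computable from the algorithm. We do not treat the mollified reduction of~\cite{JLY}.

\subsection{Related work}

\paragraph{Equivalences.}
The reduction of~\cite{LNW} builds on Ganguly's work on deterministic algorithms~\cite{Gan}. It was extended to strict streams and to several passes in~\cite{AHLW}. Hosseini, Lovett, and Yaroslavtsev~\cite{HLY} gave a Fourier-analytic reduction for modular updates, which uses $O(n^2)$ updates over $\mathbb F_2$. The reduction of~\cite{JLY} carries this approach to the integers and is the closest earlier work. We take from~\cite{HLY,JLY} the method of conditioning on a sequence of memory states and generating the large Fourier spectrum by a dissociated set, as in~\cite{Cha}. Lemma~\ref{lem:shift} and the volume estimate in Section~\ref{sec:test} are adapted from~\cite{JLY}. Reductions to sketching are also used for geometric streams, where the universe is very large; see for example~\cite{PSW}.

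\paragraph{Separations.}
Kallaugher and Price~\cite{KP} give exponential separations for short streams and for streams with small intermediate entries. Further separations under restricted deletions appear in~\cite{JW,CCMW}. Item~1 of Theorem~\ref{thm:lower} uses the sampling idea of Jayaram and Woodruff~\cite{JW}. Item~2 uses an addressing function, in the spirit of the separation of one-way from simultaneous communication in~\cite{BJKS}.

\paragraph{Linearity testing and lattices.}
Our test combines the self-correction of Blum, Luby, and Rubinfeld~\cite{BLR} with the doubling argument of Hyers~\cite{Hye}. Its use of sums of many independent samples is related to direct sum testing~\cite{DDGKS}. Section~\ref{sec:small} proves an inverse Littlewood--Offord statement in the sense of~\cite{TV}. It uses Banaszczyk's Gaussian sums~\cite{Ban}, and sublattices of extremal determinant as in the reverse Minkowski theorem~\cite{RS}.

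\section{Technical overview}

By the minimax principle we may fix a distribution $\mu$ on inputs. The streams that we construct may depend on $\mu$, but not on the random seed of the algorithm.

\paragraph{Decoys.}
Suppose that the input is a sum $v_1+\cdots+v_B$ of a few vectors. For each $j$, publish a list of decoys distributed as $v_j$, and insert $v_j$ together with a random subset of its decoys. An $S$-bit state barely depends on whether $v_j$ was present. Hence the states can be sampled publicly. Once they are fixed, the information about $v_j$ lies in the subset that accompanied it. It remains to delete the subsets. This is a turnstile problem whose coordinates are the decoys, so it has small dimension. A reduction in small dimension gives maps $\Psi_j$ into a group $\Gamma$ of order about $2^S$, such that $\sum_j\Psi_j(v_j)$ determines the answer.

\paragraph{Null triples.}
The maps $\Psi_j$ need not be linear. We therefore let the vectors $v_j$ consist of the input together with many random triples $(a,b,c)$ with $a+b+c=0$. The triples do not change the answer, but they add noise in $\Gamma$. The only characters of $\Gamma$ that survive this noise are those under which the encoding of a typical triple is close to zero. Under these characters the encoding passes a linearity test.

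\paragraph{A linearity test with sparse queries.}
An input may have $k$ nonzero coordinates, so each must be decoded with error about $1/k$. We can afford only a few queries of norm about $k$. Two devices resolve this. First, one query adds up about $k$ independent small triples. An event of small probability can be strongly influenced by few of them, so self-correction succeeds on all but about a $1/k$ fraction of small triples. Second, we include the multiple $2^j$ of each small triple at rate $2^{-j}$. This costs the same for every $j$, and it reveals $j$ further binary digits of the linear map. The extra digits enlarge the group, which is the source of the factor $\log k/\log P$.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:small} proves the reduction in small dimension, with almost no loss in the number of states. Section~\ref{sec:decoy} constructs the additive encoding, and Section~\ref{sec:test} gives the linearity test. Sections~\ref{sec:main} and~\ref{sec:lower} prove Theorems~\ref{thm:main} and~\ref{thm:lower}.

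\section{Preliminaries and notations}\label{sec:prelim}

We write $\log$ for the base-two logarithm, $\T=\R/\Z$, and $e(\theta)=e^{2\pi i\theta}$. The symbol $\|\cdot\|$ is the Euclidean norm, and $\|\cdot\|_\T$ is the Euclidean distance to the integer lattice. Note that $1-\cos2\pi\theta\ge8\|\theta\|_\T^2$. Throughout, $\eta\le10^{-3}$ is the reciprocal of an integer, and all implied constants are absolute.

\subsection{Streaming algorithms and linear sketches}

A \emph{stream} is a sequence of updates $\pm e_i$. Its length is the number of updates, and its final vector is their sum. It is \emph{strict} if all prefix sums are nonnegative. The block $\can(v)$ adds $v$ with $\|v\|_1$ updates, one coordinate after another.

An \emph{$S$-bit algorithm} has a public random seed, which is not charged to its space. For each seed it has at most $2^S$ states. Its transitions and its output may use fresh coins, and its outputs lie in a countable set. This includes the public-coin algorithms of~\cite{JLY}. Transitions that depend on the position in the stream can be accommodated by adding a counter to the state.

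A \emph{linear sketch} is a distribution over pairs consisting of a homomorphism $\cA$ from $\Z^n$ to an Abelian group and a decoder that sees only $\cA x$. Its \emph{size} is the maximum of $\log|\cA(\Z^n)|$. It has \emph{dimension} $d$ if the group is $\T^d$. We allow the decoder to toss coins, since these can be moved into the seed.

\subsection{Two bounds on total variation}

\begin{lemma}[Hiding one bit]\label{lem:hide}
Let $z_1,\ldots,z_m$ be independent uniform bits, and let $s$ be a random variable with at most $w$ values. Let $d_l$ be the total variation distance between the laws of $s$ given $z_l=0$ and given $z_l=1$. Then $\frac1m\sum_ld_l\le\sqrt{2\ln w/m}$.
\end{lemma}
\begin{proof}
Pinsker's inequality gives $d_l^2\le2I(z_l;s)$, and independence gives $\sum_lI(z_l;s)\le\ln w$.
\end{proof}

Let $G$ be $\Z^n$ or a finite Abelian group. For a character $\chi:G\to\T$, put $\widehat\nu(\chi)=\sum_x\nu(x)e(-\chi(x))$. We write $\delta_v$ for the point mass at $v$.

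\begin{lemma}[Translation invariance]\label{lem:shift}
Let $\nu$ be a probability measure on $G$ supported on at most $M$ points, let $v\in G$, and let $0<\tau\le1/4$. Suppose that every character satisfies $\|\chi(v)\|_\T\le\tau$ or $|\widehat\nu(\chi)|\le\zeta$. Then $\dTV(\nu,\nu*\delta_v)\le13\tau+4\zeta M$.
\end{lemma}
\begin{proof}
Let $\kappa:\T\to\R$ equal $x$ on $[-\tau,\tau]$, return linearly to $0$ at $\pm2\tau$, and vanish elsewhere. Expand $1-e(-\kappa(x))=\sum_jc_je(-jx)$. Parseval's identity gives $\sum|c_j|^2\le16\pi^2\tau^3$ and $\sum j^2|c_j|^2=4\tau$. Since $\sum_j(\tau^{-2}+j^2)^{-1}\le4\tau$, Cauchy--Schwarz gives $\sum|c_j|\le26\tau$.

Put $r=(\delta_0-\delta_v-\sum_jc_j\delta_{jv})*\nu$. Its Fourier transform vanishes when $\|\chi(v)\|_\T\le\tau$, and has modulus at most $4\zeta$ otherwise. Thus $|r|\le4\zeta$ pointwise. Summing over the support of $\nu-\nu*\delta_v$ gives $\|\nu-\nu*\delta_v\|_1\le26\tau+8\zeta M$.
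\end{proof}

\subsection{Lattices and Gaussian sums}

The determinant and the dual $L^*$ of a lattice $L$ are taken in its span, and $\det\{0\}=1$. We write $\lambda_1(L)$ for the length of a shortest nonzero vector. For a primitive sublattice $L'$, we identify $L/L'$ with the projection of $L$ orthogonally to $L'$. Then $\det L=\det L'\cdot\det(L/L')$. In particular, if $\langle y,\cdot\rangle$ is integer-valued and not identically zero on $L$, then
\begin{equation}\label{eq:section}
\det(L\cap y^\perp)\le\|y\|\det L.
\end{equation}
For a discrete set $X$, put $\rho(X)=\sum_{x\in X}e^{-\pi\|x\|^2}$.

\begin{fact}[Gaussian sums, see~\cite{Ban}]\label{fact:gauss}
Let $L$ have rank $r\le N$.
\begin{enumerate}
\item $\rho(L+c)\le\rho(L)=\rho(L^*)/\det L$ for every vector $c$.
\item $\rho(L)\le s^r\rho(sL)$ for $s\ge1$, and $\rho(L)\le\rho(L')\rho(L/L')$ for primitive $L'\le L$.
\item If $\lambda_1(L)\ge\sqrt N$, then $\rho(L)\le\exp(2^{-N})$.
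\end{enumerate}
\end{fact}
\begin{proof}
Part~1 is Poisson summation, and it implies part~2. Part~3 follows from $\rho(L)-1\le e^{-3\pi N/4}\rho(\frac12L)\le4^{-N}\rho(L)$.
\end{proof}

\section{The reduction in small dimension}\label{sec:small}

We will apply the following statement with the decoys as coordinates. It refers to no particular problem, and its streams do not depend on the algorithm.

\begin{proposition}\label{prop:small}
For each $z\in\{-1,0,1\}^n$ there is a distribution $\mathcal S_z$ on streams with final vector $z$ and length $(n/\eta)^{O(1)}$, such that the following holds. For every algorithm with $w$ states there is a linear sketch with at most $e^{6\eta}w$ values whose output on each $z$ is within total variation distance $O(\eta)$ of the output of the algorithm on $\mathcal S_z$.
\end{proposition}

\subsection{Gaussian mass and sublattices of small index}

A Gaussian sum is approximately the reciprocal of the least determinant of a sublattice, with an error that is usually exponential in the rank. The error disappears if sublattices of the wrong rank have larger determinants.

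\begin{lemma}\label{lem:mass}
Let $L$ have rank $N$. Suppose that every sublattice of every rank $r\ge0$ has determinant at least $\beta N^{2|r-n|}$. Then $\rho(L)\le\exp(3\cdot2^{-N})/\beta$.
\end{lemma}
\begin{proof}
Let $L_+$ minimize $N^{-\operatorname{rank}(L')/2}\det L'$ over all sublattices $L'\le L$. Let $L_-$ minimize $N^{\operatorname{rank}(L')/2}\det L'$ over all $L'\le L_+$. Both are primitive. Put $L_0=L_+/L_-$, and let $s$ be its rank. Compare each minimizer with the lattices obtained by adjoining one vector or by taking a section as in~\eqref{eq:section}. This gives
\[
\lambda_1(L/L_+),\ \lambda_1(L_-^*)\ge\sqrt N,
\qquad
\lambda_1(L_0),\ \lambda_1(L_0^*)\ge1/\sqrt N.
\]
Put $a=\exp(2^{-N})$. Fact~\ref{fact:gauss} gives $\rho(L/L_+)\le a$ and $\rho(L_-)\le a/\det L_-$. After scaling by $N$, it also gives $\rho(L_0),\rho(L_0^*)\le aN^s$. Hence
\[
\rho(L)\le\rho(L_-)\rho(L_0)\rho(L/L_+)\le\frac{a^3N^s}{\max\{\det L_-,\det L_+\}}.
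\]
The rank of one of $L_\pm$ differs from $n$ by at least $s/2$, so the denominator is at least $\beta N^s$.
\end{proof}

\begin{lemma}\label{lem:round}
Let $A\in\R^{m\times n}$, $N=n+m$, $t\ge1$, and $R=9N^3t$. Let $W$ be the least index of a sublattice $\Lambda\le\Z^n$ such that
\begin{equation}\label{eq:kernel}
\|Av\|_\T\le2\|v\|/t\qquad\text{for all }v\in\Lambda.
\end{equation}
Then $\cL=\{(x/R,\,R(Ax+z)):x\in\Z^n,z\in\Z^m\}$ satisfies $\rho(\cL)\le\exp(3\cdot2^{-N})R^n/W$.
\end{lemma}
\begin{proof}
Call the first $n$ coordinates horizontal and the others vertical. We work with $\cL_t=\{(x,t(Ax+z))\}$, which is mapped onto $\cL$ by $(x,y)\mapsto(x/R,Ry/t)$. Its dual is $\{(a-A^\top c,c/t):a\in\Z^n,c\in\Z^m\}$. By rounding, every point of $\R^N$ is within $t\sqrt N/2$ of $\cL_t$ and within $\sqrt N/2$ of $\cL_t^*$.

Let $L'\le\cL_t$ have rank $r$. Choose an orthonormal basis $v_1,\ldots,v_r$ of its span whose vertical parts are pairwise orthogonal. The horizontal parts are then pairwise orthogonal too. Call $v_j$ \emph{steep} if its vertical part has norm greater than $1/\sqrt2$. Let $q$ be the number of steep vectors, and let $V$ be the span of the others. The horizontal vectors orthogonal to $V$ form a space $F$ of dimension $p=n-r+q$. On $V\oplus F$, the vertical norm is at most the horizontal norm. The image of $L'$ in $\cL$ has determinant
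\begin{equation}\label{eq:stretch}
D\ge R^{-r}\bigl(R^2/(\sqrt2t)\bigr)^q\det L'.
\end{equation}

\emph{Removing the steep directions.}
For each steep $v_j$, take $y_j\in\cL_t^*$ within $\sqrt N/2$ of $5Nv_j$. Let $L''$ consist of the vectors of $L'$ orthogonal to all $y_j$. A vector $v$ in its span has $|\langle v,v_j\rangle|\le\|v\|/(10\sqrt N)$ for every steep $v_j$, so it is within $\|v\|/10$ of $V$. Thus $L''$ has rank exactly $r-q$. By~\eqref{eq:section}, $\det L''\le(6N)^q\det L'$.

\emph{Adding the missing directions.}
Let $f_1,\ldots,f_p$ be an orthonormal basis of $F$, and take $u_i\in\cL_t$ within $t\sqrt N/2$ of $5Ntf_i$. Let $M$ be generated by $L''$ and the $u_i$. Consider a vector $v=v''+\sum_i\alpha_iu_i/(5Nt)$ with $v''\in\operatorname{span}L''$. Let $v_0$ be the projection of $v''$ to $V$, and put $v^\circ=v_0+\sum_i\alpha_if_i$. Then
\[
\|v-v^\circ\|\le(\|v_0\|+\|\alpha\|)/9\le\|v^\circ\|/6.
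\]
So the horizontal norm of $v$ is at least $(2^{-1/2}-1/6)\|v^\circ\|$, and its vertical norm is at most $(2^{-1/2}+1/6)\|v^\circ\|$. The ratio of these bounds is less than $2$. Therefore $M$ has rank $n$, and it projects injectively onto a sublattice of $\Z^n$ that satisfies~\eqref{eq:kernel}. It follows that
\[
W\le\det M\le(6Nt)^p(6N)^q\det L'.
\]
Together with~\eqref{eq:stretch}, this gives
\[
R^nD\ge W\Bigl(\frac R{6Nt}\Bigr)^p\Bigl(\frac R{6\sqrt2Nt}\Bigr)^q\ge WN^{2(p+q)}\ge WN^{2|r-n|}.
\]
Now apply Lemma~\ref{lem:mass} with $\beta=W/R^n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:small}}

For a large constant $C_0$, set
\[
N=\lceil C_0n\log(n/\eta)\rceil,\qquad t=N/\eta,\qquad R=9N^3t,\qquad T=R^2N^2/\eta.
\]
We choose $C_0$ so that $(2TRN+1)^n\le\eta2^N$ and $\lceil t\sqrt n\rceil^n\le2^{N-n}$. Let $\gamma(x)$ be proportional to $e^{-\pi\|x\|^2/R^2}$ on $\{-RN,\ldots,RN\}^n$. Its normalizing constant is at least $(R-2)^n\ge e^{-\eta}R^n$. The stream $\mathcal S_z$ is
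\[
\can(X_1),\ \ldots,\ \can(X_T),\ \can\Bigl(z-\sum_iX_i\Bigr),\qquad X_i\sim\gamma\text{ independent}.
\]

\emph{Conditioning on the states.}
Fix the seed, and let $\sigma=(\sigma_0,\ldots,\sigma_T)$ consist of the initial state and the states after the first $T$ blocks. Let $\beta_i$ be the probability that a block drawn from $\gamma$ leads from $\sigma_{i-1}$ to $\sigma_i$. Then $\Pr[\sigma]=\prod_i\beta_i$. Given $\sigma$, the $X_i$ are independent, with laws $\mu_i\le\gamma/\beta_i$. Put $\nu=\mu_1*\cdots*\mu_T$.

The sketch samples the seed and $\sigma$. If $\prod_i\beta_i<\eta w^{-T}$, which has probability at most $\eta$, it uses the zero map. Assume that this does not happen.

\emph{The large spectrum.}
Call $\xi\in\T^n$ heavy if $|\widehat\nu(\xi)|\ge2^{-N}$. Take a maximal list $a_1,\ldots,a_m$ of heavy frequencies all of whose nontrivial $\{0,\pm1\}$-combinations have norm greater than $1/t$. Its subset sums are $1/t$-separated, so $2^m\le\lceil t\sqrt n\rceil^n$ and $m\le N-n$. Append zeros to make $m=N-n$, and let $A$ have lifts of the $a_j$ as its rows. Let $\Lambda$ and its index $W$ be as in Lemma~\ref{lem:round}. The sketch is the quotient map $\Z^n\to\Z^n/\Lambda$.

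\emph{The number of values.}
Put $f(\theta)=\sum_{u\in\Z^m}e^{-\pi R^2\|\theta+u\|^2}$. By Fact~\ref{fact:gauss} and Lemma~\ref{lem:round}, every $\theta$ satisfies
\[
\E_\gamma f(AX-\theta)\le e^\eta R^{-n}\rho(\cL)\le e^{4\eta}/W.
\]
Choose $\theta_i\in\T^m$ with $\E_{\mu_i}\cos2\pi(\langle a_j,X\rangle-\theta_{ij})=|\widehat\mu_i(a_j)|$ for all $j$. Then
\[
8\sum_i\E_{\mu_i}\|AX-\theta_i\|_\T^2\le\sum_{i,j}\bigl(1-|\widehat\mu_i(a_j)|\bigr)\le\sum_j\ln\frac1{|\widehat\nu(a_j)|}\le N^2.
\]
Jensen's inequality and $\mu_i\le\gamma/\beta_i$ give
\[
-\pi R^2\,\E_{\mu_i}\|AX-\theta_i\|_\T^2\le\ln\E_{\mu_i}f(AX-\theta_i)\le\ln(1/\beta_i)+4\eta-\ln W.
\]
Averaging over $i$ yields $\ln W\le\ln w+\ln(1/\eta)/T+4\eta+R^2N^2/T\le\ln w+6\eta$.

\emph{Decoding.}
Given the coset of $z$, the decoder picks a representative $z'\in\{-1,0,1\}^n$, draws $X\sim\nu$, and runs the algorithm from $\sigma_T$ on $\can(z'-X)$. The vector $v=z-z'$ lies in $\Lambda$ and has norm at most $2\sqrt n$. By maximality, every heavy $\xi$ is within $1/t$ of a $\{0,\pm1\}$-combination of the $a_j$. Hence
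\[
\|\langle\xi,v\rangle\|_\T\le(2\sqrt N+1)\|v\|/t\le6\eta.
\]
Since $\nu$ is supported on at most $\eta2^N$ points, Lemma~\ref{lem:shift} shows that $z-X$ and $z'-X$ are within total variation distance $O(\eta)$. \qed

\section{Additive encodings in any dimension}\label{sec:decoy}

We now remove the dimension. The price is that the encoding is additive only across the given pieces of the input.

\begin{proposition}[Additive encoding]\label{prop:decoy}
Let $v=(v_1,\ldots,v_B)$ be a finitely supported random tuple of vectors in $\Z^n$, possibly dependent, with $\E\sum_j\|v_j\|_1\le\kappa$. There is a random stream, coupled with $v$, with the following properties.
\begin{enumerate}
\item Its final vector is $\sum_jv_j$, it is strict whenever this vector is nonnegative, and its expected length is at most $\kappa(BS/\eta)^{O(1)}$.
\item For every $S$-bit algorithm one can sample, independently of $v$, an Abelian group $\Gamma$ of order at most $e^{6\eta}2^S$, maps $\Psi_j:\Z^n\to\Gamma$ with $\Psi_j(0)=0$, and a decoder $g$, such that
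\[
\bigl(v,\ g(\textstyle\sum_j\Psi_j(v_j))\bigr)\quad\text{and}\quad(v,\ \text{output of the algorithm})
\]
are within total variation distance $O(\eta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Split each $v_j$ into its positive and negative parts, and list all positive parts first. This doubles $B$, and the two encodings of the parts of $v_j$ add up to an encoding of $v_j$. We may thus assume that the partial sums of $v$ are nonnegative whenever the total is.

\emph{The stream.}
Let $m=B^2S/\eta^2$. For each $j$, draw decoys $u_{j,1},\ldots,u_{j,2m}$ from the marginal law of $v_j$, and draw $m_j$ uniformly from $\{m,\ldots,2m-1\}$. Let $z_{j,l}$ be a uniform bit for $l\le m_j$, and let $z_{j,l}=0$ for $l>m_j$. All these draws are independent of each other and of $v$. Use Proposition~\ref{prop:small} in dimension $n'=2mB$, with one coordinate $e_{j,l}$ for each decoy, and let $K-1$ bound the length of its streams. Put $o=K\sum_{j,l}|u_{j,l}|$, where absolute values are taken entrywise. The stream has four parts:
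\begin{enumerate}
\item[(a)] $\can(o)$;
\item[(b)] $\can(v_j+\sum_lz_{j,l}u_{j,l})$ for $j=1,\ldots,B$;
\item[(c)] a sample of $\mathcal S_{-z}$ in which each update $\pm e_{j,l}$ is replaced by $\can(\pm u_{j,l})$;
\item[(d)] $\can(-o)$.
\end{enumerate}
After each block of (b) or (c), the vector is the sum of $o$, a partial sum of $v$, and a combination of decoys with coefficients in $[-K,K]$. Coordinates move monotonically within a block. This proves strictness. The expected length is $O(Km\kappa)$.

\emph{The states barely depend on $v$.}
Let $\omega$ consist of the seed, the decoys, and the numbers $m_j$. Let $\sigma_0$ be the state after (a), and let $\sigma_j$ be the state after the $j$th block of (b). Given $\omega$ and $v$, the sequence $\sigma$ is a Markov chain. Define the \emph{reference chain} by replacing every $v_j$ by $0$. We claim that the expected total variation distance between the two chains is at most $3\eta$.

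Couple the chains until they first differ. The expected distance is then at most
\[
\sum_j\E\,\Delta(s;\,u_{j,1},\ldots,u_{j,m_j};\,v_j).
\]
In the $j$th term, $s$ is the state $\sigma_{j-1}$ of the reference chain, and $\Delta\in[0,1]$ is the total variation distance between the laws of the next state with and without $v_j$.

Fix $j$ and the seed. The state $s$ is independent of $(v,m_j)$. It depends on the $j$th list of decoys only through $o$, so this list is exchangeable given $s$. By the chain rule,
\[
\sum_lI(u_{j,l+1};\,s,u_{j,1},\ldots,u_{j,l})\le S\ln2.
\]
Since $m_j$ is uniform on $m$ values, Pinsker's inequality shows that replacing $v_j$ by the unused decoy $u_{j,m_j+1}$ changes $\E\Delta$ by at most $\sqrt{S/m}$. After this replacement, give that decoy a uniform bit as well. Then $\Delta$ is the distance between the laws of the next state given the two values of this bit. Apply Lemma~\ref{lem:hide} to the $m_j+1$ bits, with $s$, $m_j$, and the decoys fixed. By exchangeability all the bits contribute equally in expectation, so $\E\Delta\le\sqrt{2S/m}$. Each term is therefore at most $3\sqrt{S/m}=3\eta/B$, which proves the claim.

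\emph{The encoding.}
Sample $\omega$, and sample $\sigma$ from the reference chain. Independently for each $j$ and $x\in\Z^n$, sample $r_j(x)\in\Z^{n'}$ from the law of $\sum_lz_{j,l}e_{j,l}$, conditioned on $\omega$ and on the event that $\can(x+\sum_lz_{j,l}u_{j,l})$ leads from $\sigma_{j-1}$ to $\sigma_j$. Put $r_j(x)=0$ if this event is impossible.

In the real run, given $(v,\omega,\sigma)$, the $B$ groups of bits are independent and have exactly these laws with $x=v_j$. By the claim, the real tuple $(v,\omega,\sigma,z)$ is within distance $3\eta$ of the sampled tuple $(v,\omega,\sigma,\sum_jr_j(v_j))$.

For fixed $(\omega,\sigma)$, the rest of the run is an algorithm on $\Z^{n'}$ with $2^S$ states. It starts in $\sigma_B$, reads $\mathcal S_{-z}$, and processes (d) as part of its output step. Proposition~\ref{prop:small} gives a random homomorphism $\cA'$ onto a group $\Gamma$ of order at most $e^{6\eta}2^S$, and a decoder that simulates this algorithm from $\cA'(-z)$. Put $\Psi_j(x)=\cA'(r_j(0)-r_j(x))$. The decoder $g$ subtracts the constant $\sum_j\cA'r_j(0)$ and then applies the decoder of $\cA'$.
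\end{proof}

\section{A linearity test with sparse queries}\label{sec:test}

Call a triple of vectors \emph{null} if its entries sum to zero. In this section $2\le P\le k$ and $h=\lceil\log k\rceil$.

\begin{proposition}[Linearity test]\label{prop:test}
Let $\mu$ be a distribution on $\{y\in\Z^n:\|y\|_1\le k\}$. There is a finitely supported distribution $\cT$ on null triples, whose entries have expected $\ell_1$ norm $O(kh^2)$, with the following property.

Let $\Pi\le\T^d$ be a finite subgroup, and let $0<\theta\le1/(100P)$. Let $\psi:\Z^n\to\Pi$ be a random function with $\psi(0)=0$, and let $\psi_1,\psi_2,\psi_3$ be independent copies. Suppose that
\begin{equation}\label{eq:pass}
\Pr_{(a,b,c)\sim\cT}\bigl[\|\psi_1(a)+\psi_2(b)+\psi_3(c)\|_\T>\theta\bigr]\le\eta.
\end{equation}
Then there is a homomorphism $\cA:\Z^n\to\T^d$ with $\log|\cA(\Z^n)|\le\log|\Pi|\cdot\log k/\log P$ such that
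\[
\|\psi(y)-\cA y\|_\T=O(\theta Ph)
\]
with probability $1-O(\eta)$ over $y\sim\mu$ and $\psi$.
\end{proposition}

\subsection{The test}

Let $J=\lfloor\log(k/P)\rfloor$ and $J_l=\max\{J-l,0\}$. Write $y$ as a sum of $2^h$ vectors, of which $\|y\|_1$ have the form $\pm e_i$ and the others are zero. Place them at the leaves of a complete binary tree, and label each node by the sum of the leaves below it. An internal node of height $l$ gives a \emph{split} $(b,c)$ of height $l$, consisting of the labels of its children. Each leaf $-e_i$ gives a split $(e_i,-e_i)$ of height $0$.

We associate a weighted list of pairs with $y$. For each split $(b,c)$ of height $l$ and each $0\le j\le J_l$, the list contains the four pairs
\begin{equation}\label{eq:pairs}
(2^jb,2^jc)\qquad\text{and}\qquad(2^jv,2^jv)\ \text{ for }v=b,\ c,\ b+c,
\end{equation}
each with weight $2^{-j}$. It also contains $(y,0)$ with weight $1$. The total weight is at most $m=17\cdot2^h$, and we give the remaining weight to $(0,0)$. Let $\mathcal F$ be the distribution that draws $y\sim\mu$ and then a pair from its list, with probability proportional to the weight. The splits of each height have total $\ell_1$ norm at most $2k$. So a pair from $\mathcal F$ has expected norm $O(kh^2/m)$.

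Define a distribution $\cN$ on null triples as follows. With probability $1/2$, output $(0,0,0)$. Otherwise draw $(b,c)\sim\mathcal F$, choose one of $(b,c,-b-c)$ and $(b+c,-b-c,0)$ uniformly, and permute its entries uniformly. Let $\cN_1$ be the common law of the three entries. Let $\cN'$ be the law of $(v,v',-v-v')$ for independent $v,v'\sim\cN_1$. Let $X$ be a sum of $m-1$ independent samples from $\cN_1$, and let $y\sim\mu$ be independent of $X$.

The distribution $\cT$ is the uniform mixture of four tests:
\begin{enumerate}
\item[(T1)] the sum of $m$ independent samples from $\cN$;
\item[(T2)] the sum of $m$ independent samples from $\cN'$;
\item[(T3)] $(y,\,-X-y,\,X)$;
\item[(T4)] $(0,\,-X-y,\,X+y)$.
\end{enumerate}
The expected norms are $O(kh^2)$. Assume~\eqref{eq:pass}, so that each test fails with probability at most $4\eta$.

\subsection{Self-correction}

The point of the next lemma is the factor $1/m$ in the first bound. Put $\theta_1=16\theta$.

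\begin{lemma}\label{lem:correct}
There is a function $\phi:\Z^n\to\Pi$ with $\phi(0)=0$ such that
\[
\Pr_{(b,c)\sim\mathcal F}\bigl[\|\phi(b+c)-\phi(b)-\phi(c)\|_\T>\theta_1\bigr]=O(\eta/m),
\qquad
\Pr_{y\sim\mu,\,\psi}\bigl[\|\psi(y)-\phi(y)\|_\T>4\theta\bigr]=O(\eta).
\]
\end{lemma}
\begin{proof}
Consider (T1) or (T2), and let $f(\tau)$ be its failure probability given that the first sample is $\tau$. The centered conditional expectations of the failure indicator, given each of the $m$ samples, are its projections onto mutually orthogonal subspaces. By symmetry they all have variance $\operatorname{Var}f$. Bessel's inequality gives $m\operatorname{Var}f\le4\eta$. Call $\tau$ \emph{typical} if $f(\tau)\le0.01$. Since $\E f\le0.004$, Chebyshev's inequality shows that a sample is typical with probability $1-O(\eta/m)$. In (T1) the zero triple is typical, because it has probability at least $1/2$.

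Call $v$ \emph{stable} if $(v,0,-v)$ and $(0,v,-v)$ are both typical for (T2). As $\cN_1(0)\ge1/2$, a sample from $\cN_1$ is stable with probability $1-O(\eta/m)$. Let $v$ be stable, and let $X'$ be an independent copy of $X$. With probability at least $0.98$, both
\[
\psi_1(X+v)+\psi_2(X')+\psi_3(-X-X'-v)
\quad\text{and}\quad
\psi_1(X)+\psi_2(X'+v)+\psi_3(-X-X'-v)
\]
have norm at most $\theta$. Thus two independent copies of $D_v=\psi(X+v)-\psi(X)$ are within $2\theta$ of each other with probability at least $0.98$. We can therefore choose $\phi(v)\in\Pi$ with
\begin{equation}\label{eq:concentrate}
\Pr[\|D_v-\phi(v)\|_\T\le2\theta]\ge0.98.
\end{equation}
Take $\phi(0)=0$, and put $\phi(v)=0$ if $v$ is not stable.

Let $(a,b,c)$ be typical for (T1) and have stable entries. Run (T1) with first sample $(a,b,c)$ and with first sample zero, keeping all other randomness the same. The difference of the two tested sums is $D_a+D_b+D_c$, where each term has the marginal law defined above. It has norm at most $2\theta$ with probability at least $0.98$. By~\eqref{eq:concentrate} and a union bound,
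\[
\|\phi(a)+\phi(b)+\phi(c)\|_\T\le8\theta.
\]
For $(b,c)\sim\mathcal F$, this applies to both $(b,c,-b-c)$ and $(b+c,-b-c,0)$ with probability $1-O(\eta/m)$. Subtracting proves the first bound.

The pair $(y,0)$ has weight $1$, so $y\sim\mu$ is stable with probability $1-O(\eta)$. Subtracting (T4) from (T3) gives $\|\psi_1(y)-D_y\|_\T\le2\theta$ with probability at least $1-8\eta$, where $D_y=\psi_3(X+y)-\psi_3(X)$. By Markov's inequality, with probability at least $1-16\eta$ over $(y,\psi_1)$ this event has conditional probability at least $1/2$. For stable $y$ it then intersects the event in~\eqref{eq:concentrate}. This proves the second bound.
\end{proof}

\subsection{Refinement to a linear map}

Call a pair $(b,c)$ \emph{bad} if $\|\phi(b+c)-\phi(b)-\phi(c)\|_\T>\theta_1$. Let $\Delta(v)\in\R^d$ be the shortest lift of $\phi(2v)-2\phi(v)$ if $(v,v)$ is not bad, and let $\Delta(v)=0$ otherwise. Thus $\|\Delta(v)\|\le\theta_1$ always. Define
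\[
\phi_s(v)=\phi(v)+\sum_{j<s}2^{-j-1}\Delta(2^jv)\in\T^d,
\qquad
\cA x=\sum_ix_i\,\phi_J(e_i).
\]

\begin{lemma}\label{lem:split}
Let $(b,c)$ be a split of height $l$, and put $s=J_l$. Let $j^*$ be the least $j\le s$ for which one of the pairs in~\eqref{eq:pairs} is bad, or $s+1$ if there is none. If $j^*\ge1$, then
\[
\|\phi_s(b+c)-\phi_s(b)-\phi_s(c)\|_\T\le8\theta_12^{-j^*}.
\]
\end{lemma}
\begin{proof}
For $j<j^*$, let $\beta_j$ be the shortest lift of $\phi(2^j(b+c))-\phi(2^jb)-\phi(2^jc)$, so that $\|\beta_j\|\le\theta_1$. Put $\Delta_j=\Delta(2^j(b+c))-\Delta(2^jb)-\Delta(2^jc)$. If $j+1<j^*$, then $\beta_{j+1}-2\beta_j-\Delta_j$ is an integer vector of norm at most $6\theta_1<1$, and so it is zero. With $i=j^*-1$, the expression to be bounded therefore has the lift
\[
\beta_0+\sum_{j<s}2^{-j-1}\Delta_j=2^{-i}\beta_i+\sum_{i\le j<s}2^{-j-1}\Delta_j.
\]
Its norm is at most $4\theta_12^{-i}$.
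\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
\emph{Accuracy.}
By Lemma~\ref{lem:correct}, the bad pairs in the list of $y\sim\mu$ have expected total weight $O(\eta)$. With probability $1-O(\eta)$ this weight is less than $1$. In that case every split has $j^*\ge1$. There are at most $2^{h-l}$ splits of height $l$, and $2^{h-l}2^{-J_l}\le2^{h-J}\le4P$. Hence
\[
\sum_{\text{splits}}2^{-j^*}\le1+\sum_{l=0}^h2^{h-l}2^{-J_l}=O(Ph).
\]

Start from $\phi(y)=\phi_{J_h}(y)$ and descend the tree. At a node of height $l$, replace $\phi_{J_l}(b+c)$ by $\phi_{J_{l-1}}(b)+\phi_{J_{l-1}}(c)$. The change is at most the bound of Lemma~\ref{lem:split}, plus $\theta_12^{-J_l}$ for the change of index. At a leaf $-e_i$, use its split to replace $\phi_J(-e_i)$ by $-\phi_J(e_i)$. We end at $\cA y$, and the changes add up to $O(\theta Ph)$. The second bound of Lemma~\ref{lem:correct} now gives $\|\psi(y)-\cA y\|_\T=O(\theta Ph)$ with probability $1-O(\eta)$.

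\emph{Size.}
Let $\widetilde\Pi\subset\R^d$ be the lattice of all lifts of $\Pi$. Let $V$ be the span of its vectors of norm at most $\theta_1$, and put $r=\dim V$. Take $r$ independent such vectors. They generate a lattice of determinant at most $\theta_1^r$. Its intersection with $\Z^d$ has index at most $|\Pi|$ in it and has determinant at least $1$. Thus $1\le|\Pi|\theta_1^r\le|\Pi|P^{-r}$.

Every $\Delta(v)$ lies in $\widetilde\Pi\cap V$. So the image of $\cA$ lies in $\bigl(\widetilde\Pi+2^{-J}(\widetilde\Pi\cap V)\bigr)/\Z^d$, and
\[
\log|\cA(\Z^n)|\le\log|\Pi|+Jr\le\log|\Pi|\Bigl(1+\frac{\log(k/P)}{\log P}\Bigr)=\log|\Pi|\cdot\frac{\log k}{\log P}.\qedhere
\]
\end{proof}

\section{From streaming algorithms to linear sketches}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\cX$ is finite, Yao's minimax principle~\cite{Yao} reduces the theorem to finding, for each distribution $\mu$ on $\cX$, a sketch with average error at most $\delta+\epsilon$. Fix $\mu$, and let $\cT$ be its test from Proposition~\ref{prop:test}.

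Take $\eta=\Theta(\epsilon)$ with a sufficiently small constant. Take $\theta=\Theta(\eta/(Ph\sqrt S))$ so small that $\theta\le1/(100P)$ and the accuracy in Proposition~\ref{prop:test} is at most $\eta/(2\sqrt S)$. Put
\[
T=\Bigl\lceil\frac{S(S+1/\eta)}{\eta\theta^2}\Bigr\rceil,\qquad B=(3T+1)^2/\eta.
\]

\emph{Encoding the input with null triples.}
Draw $y\sim\mu$ and $T$ independent triples. Each triple is zero with probability $1/2$, and is otherwise drawn from $\cT$. Assign each of these $3T+1$ vectors an independent uniform position in $[B]$, and let $v_j$ be the sum of the vectors in position $j$. Then $\sum_jv_j=y$ and $\E\sum_j\|v_j\|_1=O(Tkh^2)$.

Apply Proposition~\ref{prop:decoy}. Its stream ends at $y$, is strict if $y\ge0$, and has expected length $k(PS\log k/\epsilon)^{O(1)}$. For large $C$, Markov's inequality shows that it exceeds the permitted length with probability at most $\eta$. So the algorithm errs on it with probability at most $\delta+\eta$.

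The proposition gives $\Gamma$, $(\Psi_j)$, and $g$, with $|\Gamma|\le2^{S+\epsilon}$. Let $\psi$ be the function $\Psi_j$ for a uniform $j\in[B]$. Except with probability $\eta$, the $3T+1$ positions are distinct, and then
\[
\sum_j\Psi_j(v_j)=\psi(y)+Z,\qquad Z=Z_1+\cdots+Z_T.
\]
Given $\Gamma$ and $(\Psi_j)$, the $Z_i$ are independent of each other and of $(y,\psi(y))$. Each is zero with probability $1/2$, and is otherwise distributed as
\[
Y=\psi_1(a)+\psi_2(b)+\psi_3(c),\qquad(a,b,c)\sim\cT.
\]
Consequently $g(\psi(y)+Z)$ is a valid output for $y$ except with probability $\delta+O(\eta)$. The sketch samples $\Gamma$, $(\Psi_j)$, and $g$. We regard them as fixed from now on.

\emph{The surviving characters.}
Let $\nu$ be the law of $Z$, and call a character $\chi:\Gamma\to\T$ heavy if $|\widehat\nu(\chi)|>\eta/|\Gamma|$. A heavy character satisfies
\[
4\,\E\|\chi(Y)\|_\T^2\le\E\bigl[1-\cos2\pi\chi(Z_1-Z_2)\bigr]=1-|\widehat\nu(\chi)|^{2/T}\le\frac2T\ln\frac{|\Gamma|}\eta\le\frac{2(S+1/\eta)}T.
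\]
Take a maximal list $\chi_1,\ldots,\chi_d$ of heavy characters with no nontrivial vanishing $\{0,\pm1\}$-combination. Its subset sums are distinct, so $2^d\le|\Gamma|$ and $d\le S$. Every heavy character is a $\{0,\pm1\}$-combination of the list.

Let $\Phi=(\chi_1,\ldots,\chi_d):\Gamma\to\T^d$ and $\Pi=\Phi(\Gamma)$. By the choice of $T$, we have $\E\|\Phi(Y)\|_\T^2\le\eta\theta^2$. Thus $\Phi\circ\psi$ satisfies~\eqref{eq:pass}. Proposition~\ref{prop:test} gives a homomorphism $\cA:\Z^n\to\T^d$ of size at most $(S+\epsilon)\log k/\log P$ such that, with probability $1-O(\eta)$,
\begin{equation}\label{eq:close}
\|\Phi(\psi(y))-\cA y\|_\T\le\eta/(2\sqrt S).
\end{equation}

\emph{Decoding.}
Given $\cA y$, the decoder chooses $u\in\Gamma$ minimizing $\|\Phi(u)-\cA y\|_\T$, draws $Z\sim\nu$, and outputs $g(u+Z)$. Under~\eqref{eq:close}, we have $\|\Phi(u-\psi(y))\|_\T\le\eta/\sqrt S$. Every heavy character then satisfies $\|\chi(u-\psi(y))\|_\T\le\eta$. By Lemma~\ref{lem:shift}, $u+Z$ and $\psi(y)+Z$ are within total variation distance $17\eta$. The average error of the sketch is therefore $\delta+O(\eta)\le\delta+\epsilon$.
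\end{proof}

\section{Optimality of the reduction}\label{sec:lower}

Two of the examples use the following observation.

\begin{lemma}\label{lem:box}
Let $Q=\{0,\ldots,B-1\}^n$. Suppose that the kernel of a deterministic sketch contains a vector $v$ with $\|v\|_1\le B/100$, and that no output is valid for both $x$ and $x+v$ when both lie in $Q$. Then the sketch is correct on at most $0.505|Q|$ points of $Q$.
\end{lemma}
\begin{proof}
If $G$ is the set of such points, then $G$ and $G+v$ are disjoint subsets of $Q\cup(Q+v)$. This set has at most $1.01|Q|$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{Item 1.}
Let $n=r$ and $B=200r\ell$. The problem is to estimate every coordinate of $x\in Q$ with error less than $\ell/2$.

The algorithm keeps each update independently with probability $p=\min\{1,400L/\ell^2\}$. It sums the kept updates in each coordinate modulo $q=\lceil2pB\rceil=O(r^3L/k)$. By Chebyshev's inequality, with probability at least $0.99$ every sum differs from $px_i$ by less than $p\ell/2$. In that case the residues determine the sums, and division by $p$ gives a valid output.

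If a sketch has at most $\ell^r$ values, two points of $\{0,\ldots,\ell\}^r$ collide. A multiple $v$ of their difference satisfies $\ell\le\|v\|_\infty\le2\ell$, and Lemma~\ref{lem:box} applies.

\emph{Item 2.}
Let $m=2^L$. A coordinate is a triple $(s,i,U)$, consisting of a side $s\in\{1,2\}$, an address $i\in[m]$, and a table $U\in\{0,1\}^m$. The inputs are the vectors $e_{(1,i,U)}+e_{(2,j,V)}$ with $U_j=V_i$, and the answer is this common bit.

For each update, the algorithm records its sign, its address, a public $O(\log L)$-bit hash of its coordinate, and the entries of its table at all earlier addresses. This takes $O(L^2)$ bits. With probability at least $0.99$, distinct coordinates in the stream have distinct hashes. The records then identify the updates to the two surviving coordinates, and the last such update supplies the answer.

For the lower bound, draw $i$, $j$, and a bit $b$ uniformly, and draw $U,V$ uniformly subject to $U_j=V_i=b$. Fix a sketch of size $c$. Given $(i,j,b)$, the values $\cA e_{(1,i,U)}$ and $\cA e_{(2,j,V)}$ are independent. By Lemma~\ref{lem:hide}, changing $b$ moves the law of each by at most $\sqrt{2c/m}$ on average. The success probability is at most $1/2+\sqrt{2c/m}$, so $c\ge m/200$.

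\emph{Item 3.}
Let $n=S$, $B=200S$, and $q=2^S+1$. The problem is to compute $f(x)=\sum_i2^{i-1}x_i\bmod q$ for $x\in Q$.

The algorithm picks a uniform public residue and uses the other $2^S$ residues as its states. It maintains $f$ of the current vector, and fails only if this value ever equals the omitted residue. That has probability at most $(L+1)/q\le0.01$.

The function $f$ is injective on the $q$ vectors of $\{0,1\}^S\cup\{-e_1\}$. A sketch with at most $2^S$ values identifies two of them. Their difference $v$ has $\|v\|_1\le2S$ and $f(v)\ne0$, so Lemma~\ref{lem:box} applies.
\end{proof}

\begin{thebibliography}{DDG+17}
\bibitem[AHLW16]{AHLW} Y.~Ai, W.~Hu, Y.~Li, and D.~P. Woodruff. New characterizations in turnstile streams with applications. In \emph{CCC}, 2016.
\bibitem[Ban93]{Ban} W.~Banaszczyk. New bounds in some transference theorems in the geometry of numbers. \emph{Math. Ann.}, 296, 1993.
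\bibitem[BJKS02]{BJKS} Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar. Information theory methods in communication complexity. In \emph{CCC}, 2002.
\bibitem[BLR93]{BLR} M.~Blum, M.~Luby, and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.}, 47, 1993.
\bibitem[CCMW26]{CCMW} Z.~Chao, J.~Cen, H.~Ma, and H.~Wang. Space-optimal algorithms for spanning forests in dynamic streams at every confidence level: with and without deletion constraints. arXiv:2611.04365, 2026.
\bibitem[Cha02]{Cha} M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.}, 113, 2002.
\bibitem[DDG+17]{DDGKS} R.~David, I.~Dinur, E.~Goldenberg, G.~Kindler, and I.~Shinkar. Direct sum testing. \emph{SIAM J. Comput.}, 46, 2017.
\bibitem[Gan08]{Gan} S.~Ganguly. Lower bounds on frequency estimation of data streams. In \emph{CSR}, 2008.
\bibitem[HLY19]{HLY} K.~Hosseini, S.~Lovett, and G.~Yaroslavtsev. Optimality of linear sketching under modular updates. In \emph{CCC}, 2019.
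\bibitem[Hye41]{Hye} D.~H. Hyers. On the stability of the linear functional equation. \emph{Proc. Natl. Acad. Sci. USA}, 27, 1941.
\bibitem[JLY26]{JLY} C.~Jiang, Y.~Liu, and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. arXiv preprint, April 2026.
\bibitem[JW18]{JW} R.~Jayaram and D.~P. Woodruff. Data streams with bounded deletions. In \emph{PODS}, 2018.
\bibitem[KP20]{KP} J.~Kallaugher and E.~Price. Separations and equivalences between turnstile streaming and linear sketching. In \emph{STOC}, 2020.
\bibitem[LNW14]{LNW} Y.~Li, H.~L. Nguyen, and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. In \emph{STOC}, 2014.
\bibitem[PSW26]{PSW} A.~Padaki, K.~Singal, and E.~Waingarten. A near-optimal space lower bound for Euclidean diameter estimation in dynamic streams. arXiv:2609.19089, 2026.
\bibitem[RS17]{RS} O.~Regev and N.~Stephens-Davidowitz. A reverse Minkowski theorem. In \emph{STOC}, 2017.
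\bibitem[TV09]{TV} T.~Tao and V.~Vu. Inverse Littlewood--Offord theorems and the condition number of random discrete matrices. \emph{Ann. of Math.}, 169, 2009.
\bibitem[Yao77]{Yao} A.~C.-C. Yao. Probabilistic computations: toward a unified measure of complexity. In \emph{FOCS}, 1977.
\end{thebibliography}
\end{document}
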